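\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,left=2.25cm,right=2.25cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[1]
\newcommand\ZZ{{\mathbb Z}}
\newcommand\FF{{\mathbb F}}
\newcommand\sP{{\mathsf P}}
\newcommand\sI{{\mathsf I}}
\newcommand\sS{{\mathsf S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\dv}{\mathbf{dim}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\newtheorem*{ex*}{Example}
\title{Hall polynomials for root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In type $A$, the structure constants of Macdonald polynomials at $t=0$ are rescaled Hall polynomials.
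We show that for every reduced root system they count homomorphisms between modules over a preprojective algebra,
so that they are nonnegative whenever $1/q$ is a prime power.
The count also shows that in types $D$ and $E$ they can be negative for other $q\in(0,1)$.
Following this lead, we prove that the positivity conjectured by Stanley for Jack polynomials
is false for every irreducible root system not of type $A$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Macdonald polynomials and Hall polynomials}
The {\em Macdonald polynomials}\/ of a root system \cite{Mac00} form a basis of its character ring,
depending on two parameters $q$ and $t$. Their structure constants deform tensor product multiplicities,
and two basic questions about them are what they count, and whether they are nonnegative for $0\le q,t<1$.

On the edge $q=0$ both questions are settled. For $t=1/p$ the structure constants are those of a spherical
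Hecke algebra, and they are nonnegative for all $0\le t<1$ \cite{Schwer}. In type $A$ they are the
{\em Hall polynomials}, which enumerate subgroups of finite abelian $p$-groups \cite[Ch.~II]{Mac95},
and which Zinn-Justin \cite{ZJ} has expressed as sums over honeycombs.
Conjugation of partitions exchanges $q$ and $t$ \cite[VI.7]{Mac95}, so in type $A$ the same
Hall polynomials, up to ratios of $q$-factorials, also govern the edge $t=0$.
Other root systems have no such symmetry, and for them the edge $t=0$ is a separate problem. It is the
subject of this paper.

Let $R$ be a reduced irreducible root system with simple roots $\alpha_i$, fundamental weights $\omega_i$
and Weyl group $W$. Short roots have $|\alpha|^2=2$, and we put $d_i=|\alpha_i|^2/2$, so that
$(\omega_i,\alpha_j)=d_i\delta_{ij}$. Write $X$ for the weight lattice, $X_+$ for the set of dominant weights,
$\rho=\sum_i\omega_i$, and $\lambda^*=-w_0\lambda$. For $0<q<1$, let $q_\alpha=q^{|\alpha|^2/2}$ and
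\[
\Delta=\prod_{\alpha\in R}(e^\alpha;q_\alpha)_\infty,
\qquad
\langle f\rangle=\frac{\text{constant term of }f\Delta}{\text{constant term of }\Delta},
\]
where $(a;q)_\infty=\prod_{j\ge0}(1-aq^j)$.
The Macdonald polynomial at $t=0$, or {\em $q$-Whittaker polynomial}, $P^\lambda$, $\lambda\in X_+$,
is the $W$-invariant Laurent polynomial which is equal to the orbit sum of $e^\lambda$ plus
orbit sums that are lower in the dominance order, and is orthogonal to the latter for
$\langle f\bar g\rangle$. Here $\overline{e^\eta}=e^{-\eta}$. Define
\[
P^\lambda P^\mu=\sum_{\nu\in X_+}c^{\lambda,\mu}_\nu(q)\,P^\nu .
\]
The $P^\lambda$ have coefficients in $\ZZ[q]$ \cite{Ion} and become Weyl characters at $q=0$. Hence
$c^{\lambda,\mu}_\nu\in\ZZ[q]$, and $c^{\lambda,\mu}_\nu(0)$ is the multiplicity of $V_\nu$ in $V_\lambda\otimes V_\mu$.

\subsection{Preprojective algebras}\label{sec:intropi}
Let $p$ be a prime power. Suppose first that $R$ is simply laced. Replace each edge of its Dynkin diagram by two
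opposite arrows. The {\em preprojective algebra}\/ $\Pi$ is the path algebra of this quiver over $\FF_p$,
with one relation for each vertex: the paths of length two from that vertex to itself sum to zero.
(The usual signs disappear if one orients the diagram so that every vertex is a source or a sink.)
It is finite-dimensional \cite{DR}.

The types $B_n$, $C_n$, $F_4$, $G_2$ arise from $A_{2n-1}$, $D_{n+1}$, $E_6$, $D_4$ and a diagram automorphism
$\sigma$ of order $e=2$ or $3$: each $\alpha_i$ is the sum of an orbit of $d_i$ simple roots.
In these cases we take the preprojective algebra $\tilde\Pi$ of the simply laced diagram over $\FF_{p^e}$,
and let $\Pi$ be the $\FF_p$-algebra fixed by the composite of $\sigma$ and Frobenius.
By Galois descent, $\Pi\otimes\FF_{p^e}\cong\tilde\Pi$.

In all cases $\Pi$ has one simple module $\sS_i$ for each simple root, with endomorphism field $\FF_{p^{d_i}}$.
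Modules are always finite-dimensional, and the {\em dimension vector}\/ of a module $F$ is
$\dv F=\sum_i[F:\sS_i]\,\alpha_i$. For $\lambda=\sum_i\lambda_i\omega_i\in X_+$, let $\sP_\lambda$ and $\sI_\lambda$ be
the projective cover and the injective hull of $\bigoplus_i\sS_i^{\oplus\lambda_i}$.

Our main result is a counting formula valid for all root systems:
\begin{thm}\label{thm:main}
For all $\lambda,\mu,\nu\in X_+$ and every prime power $p$,
\[
c^{\lambda,\mu}_\nu(1/p)=p^{(|\nu|^2-|\lambda+\mu|^2)/2}\
\#\big\{f\in\Hom_\Pi(\sP_\lambda,\sI_\mu)\,:\,\dv\im f=\lambda+\mu-\nu\big\}.
\]
In particular $c^{\lambda,\mu}_\nu(1/p)\ge0$.
\end{thm}

\begin{ex*}
In type $A_1$ one has $\Pi=\FF_p$. The theorem says that the coefficient of $P^{(m+n-2r)\omega}$ in $P^{m\omega}P^{n\omega}$ is
$p^{-r(m+n-r)}$ times the number of $m\times n$ matrices of rank $r$. This is the linearization formula for continuous $q$-Hermite
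polynomials.
\end{ex*}

\begin{ex*}
In type $D_4$, label the trivalent vertex $0$ and the other three $1,2,3$, so that $\omega_0$ is the highest root.
The space $\Hom(\sP_{\omega_0},\sI_{\omega_0})$ has dimension $4$, and sorting its elements (Section~\ref{sec:D4}) gives
\begin{equation}\label{eq:D4}
P^{\omega_0}P^{\omega_0}=P^{2\omega_0}+(1-q)\Big(P^{\omega_1+\omega_2+\omega_3}+\sum_{j=1}^3P^{2\omega_j}+(1-2q)P^{\omega_0}+1\Big).
\end{equation}
The factor $1-2q$ comes from the $p-2$ points of a projective line with three points removed.
\end{ex*}

Green and Klein \cite{Klein} showed that a Hall polynomial is nonzero exactly when the corresponding
Littlewood--Richardson coefficient is. Theorem~\ref{thm:main} extends this statement:
\begin{thm}\label{thm:support}
If $R$ is simply laced, the polynomial $c^{\lambda,\mu}_\nu$ is nonzero if and only if $V_\nu$ occurs in $V_\lambda\otimes V_\mu$.
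\end{thm}

A formula for the structure constants of Macdonald polynomials of any type was given by Yip \cite{Yip}. It is a sum over alcove walks,
with terms of both signs. The closest relative of Theorem~\ref{thm:main} that we know is the theorem of Hernandez and Leclerc \cite{HL}
identifying a quantum Grothendieck ring of a loop algebra with the derived Hall algebra of a Dynkin quiver (see also \cite{SS}).
Ours may be viewed as an ungraded counterpart of theirs, though the proofs are unrelated.
Two further connections with preprojective algebras are known in the simply laced case.
The coefficients of $P^\lambda$ are Poincar\'e polynomials of varieties of submodules of $\sI_\lambda$, by \cite{Ion,FL,KN,Lus00},
and the multiplicity $c^{\lambda,\mu}_\nu(0)$ counts components of a variety of $\Pi$-modules \cite{KS}.
Finally, the factor $p-2$ is familiar from Ringel's Hall polynomials for the quiver $D_4$ \cite{Ringel}.

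\subsection{Positivity}\label{sec:intropos}
For $k\ge0$, the limit $q\to1$ of Macdonald polynomials with $t_\alpha=q_\alpha^k$ gives the {\em Heckman--Opdam polynomials}\/
$J^\lambda$ \cite{HO,Mac00}; their definition is recalled in Section~\ref{sec:HO}. In type $A$ they are the Jack polynomials.
Stanley's conjecture \cite[Conj.~8.3]{Stanley} implies that the structure constants of Jack polynomials are nonnegative for all $k>0$,
and Matveev \cite[Sect.~1.2]{Matveev} reports numerical evidence for the same property of Macdonald polynomials of type $A$ on
the square $0\le q,t<1$.

It is natural to expect this for every root system. The structure constants are nonnegative for $q=0$. They are nonnegative
at $k=\frac12$ and $k=1$, where the $J^\lambda$ are spherical functions on compact symmetric spaces. By Theorem~\ref{thm:main}
they are also nonnegative at $(q,t)=(1/p,0)$. Nevertheless, formula \eqref{eq:D4} shows that the expectation is wrong,
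and the failure is still present in the Heckman--Opdam limit:

\begin{thm}\label{thm:neg}
Suppose that $R$ is not of type $A$.
\begin{itemize}
\item[(a)] If $R$ is simply laced, one of the $c^{\lambda,\mu}_\nu$ is equal to $(1-q)(1-2q)$, and one of the structure constants
of the $J^\lambda$ is equal to
\[
\frac{24\,(1+7k-2k^2)}{(2k+1)(5k+1)(5k+3)}.
\]
These are negative for $\frac12<q<1$ and for $k>\frac{7+\sqrt{57}}4\approx3.64$ respectively.
\item[(b)] If $R$ is not simply laced, one of the structure constants of the $J^\lambda$ is negative for all $k>1$.
\end{itemize}
\end{thm}

By continuity, in each of these types some Macdonald structure constant is negative on a nonempty open subset of the square $0<q,t<1$.
Thus type $A$ is the only irreducible type in which positivity can hold. We do not decide whether it does.
Part (a) also limits the scope of honeycomb rules. The vertex weights of \cite{ZJ} are positive when the parameter lies in $(0,1)$, as their
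${}_3\phi_1$ form in \cite[Sect.~3.3]{ZJ} shows, and no rule with that property exists in types $D$ and $E$.

\begin{rmk*}
Part (b) is the easier half and may be known to specialists. The coefficients concerned vanish at $k=1$ and change sign there,
an effect close to the discrepancies between Hecke algebras and tensor products found in \cite{KLM}.
In part (a) the corresponding tensor product multiplicity is $1$, and we have found no record of either sign change.
Matveev also suggests that positivity may hold in type $A$ for $-1<q,t\le0$; Appendix~\ref{app:negt} gives a counterexample.
\end{rmk*}

\subsection{Plan of proof}
The proof in \cite{ZJ} consists of a Pieri rule and an associativity statement.
For a general root system we avoid both, by characterizing multiplication operators as the commutant of a single explicit matrix.

For $\lambda=\sum_i\lambda_i\omega_i\in X_+$ let
\[
\varphi_\lambda=\prod_i\prod_{j=1}^{\lambda_i}(1-q^{d_ij}),
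\]
and set $1/\varphi_\lambda=0$ if $\lambda\in X$ is not dominant. All our matrices have rows and columns indexed by $X_+$.
The {\em Gaussian matrix}\/ is
\[
G_{\mu\kappa}=\frac{q^{|\mu-\kappa|^2/2}}{\varphi_\kappa}.
\]
Call $M$ a {\em band matrix}\/ if $M_{\mu\nu}=0$ unless $\nu-\mu$ lies in some finite subset of $X$.
A band matrix has finitely many nonzero entries in each row and column. It can therefore be multiplied on either side with any matrix,
and the band matrices commuting with $G$ form an algebra.

\begin{prop}\label{prop:comm}
For $0<q<1$, the algebra of band matrices commuting with $G$ is commutative.
\end{prop}

We then exhibit two families of elements of this algebra.
\begin{prop}\label{prop:C}
For each $\lambda\in X_+$, the matrix $C^\lambda_{\mu\nu}=c^{\lambda,\mu}_\nu(q)$ is a band matrix commuting with $G$.
\end{prop}
\begin{prop}\label{prop:H}
Let $q=1/p$, and let $H^\lambda_{\mu\nu}$ be the right-hand side of the formula in Theorem~\ref{thm:main}.
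For each $\lambda\in X_+$, $H^\lambda$ is a band matrix commuting with $G$.
\end{prop}

These three statements imply Theorem~\ref{thm:main}. Indeed, they give $C^\mu H^\lambda=H^\lambda C^\mu$. We have
$C^\mu_{0\kappa}=\delta_{\mu\kappa}$ because $P^0=1$, and $H^\lambda_{0\kappa}=\delta_{\lambda\kappa}$ because $\sI_0=0$. Hence
\[
H^\lambda_{\mu\nu}=(C^\mu H^\lambda)_{0\nu}=(H^\lambda C^\mu)_{0\nu}=C^\mu_{\lambda\nu}=c^{\lambda,\mu}_\nu(q).
\]

The idea of studying $q$-Toda Hamiltonians, of which the $C^\lambda$ are examples, through an operator of Gaussian type that commutes with them
appears in \cite{FFJMM,DFK}. What we add is that this one commutation relation already forces commutativity, and that it is
a double counting identity for $\Pi$-modules.

Propositions~\ref{prop:comm} and~\ref{prop:C} are proved in Section~\ref{sec:gauss}. Section~\ref{sec:count} contains the proofs of
Proposition~\ref{prop:H} and Theorem~\ref{thm:support}, and Section~\ref{sec:neg} that of Theorem~\ref{thm:neg}.

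\section{The Gaussian matrix}\label{sec:gauss}
\subsection{The commutant}
We shall use the fact that the functions $\mu\mapsto q^{(\beta,\mu)}$, $\beta\in X$, are distinct characters of the monoid $X_+$.
They are therefore linearly independent on $X_+$, and on every translate of it.

\begin{lem}\label{lem:symbol}
Let $M$ be a band matrix commuting with $G$. For all $\eta\in X$ and $\mu\in X_+$, the limit
\[
s_\eta=\lim_{N\to\infty}M_{\mu+N\rho,\,\mu+N\rho+\eta}
\]
exists and is independent of $\mu$. If all the $s_\eta$ vanish, then $M=0$.
\end{lem}
\begin{proof}
Assume $M\ne0$. For $\mu,\kappa\in X_+$ put
\[
a_\eta(\mu)=M_{\mu,\mu+\eta},
\qquad
b_\eta(\kappa)=\frac{\varphi_\kappa}{\varphi_{\kappa-\eta}}\,M_{\kappa-\eta,\kappa},
\]
where an entry with a nondominant index is read as $0$. These functions vanish identically for all but finitely many $\eta$.
Multiplying the equation $(MG)_{\mu\kappa}=(GM)_{\mu\kappa}$ by $\varphi_\kappa q^{-|\mu-\kappa|^2/2}$, we get
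\[
\sum_\eta q^{|\eta|^2/2+(\eta,\mu-\kappa)}a_\eta(\mu)=\sum_\eta q^{|\eta|^2/2+(\eta,\mu-\kappa)}b_\eta(\kappa).
\]
As a function of $\kappa$, the left-hand side lies in the span of a fixed finite set of characters $q^{-(\eta,\kappa)}$.
As a function of $\mu$, the right-hand side lies in the span of a fixed finite set of characters $q^{(\eta',\mu)}$.
So both sides are equal to a finite sum $\sum_{\eta,\eta'}F_{\eta\eta'}\,q^{(\eta',\mu)-(\eta,\kappa)}$ with constant coefficients.
Compare coefficients, and write $\eta'=\eta+\beta$. We obtain finite expansions
\[
a_\eta(\mu)=\sum_{\beta\in X} a_{\eta,\beta}\,q^{(\beta,\mu)},
\qquad
b_\eta(\kappa)=\sum_{\beta\in X} b_{\eta,\beta}\,q^{(\beta,\kappa)},
\]
whose coefficients satisfy
\begin{equation}\label{eq:shear}
q^{|\eta|^2/2}\,a_{\eta,\beta}=F_{\eta,\eta+\beta}=q^{|\eta+\beta|^2/2}\,b_{\eta+\beta,\beta}.
\end{equation}
Let $B$ be the finite, nonempty set of those $\beta$ for which some $a_{\eta,\beta}$ is nonzero.
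By \eqref{eq:shear}, it is also the set of those $\beta$ for which some $b_{\eta,\beta}$ is nonzero.
Choose $\beta\in B$ with $(\beta,\rho)$ as small as possible.

There is a second relation between $a$ and $b$. By definition, if $\mu$ and $\mu+\eta$ are dominant,
\[
b_\eta(\mu+\eta)=\frac{\varphi_{\mu+\eta}}{\varphi_\mu}\,a_\eta(\mu).
\]
For fixed $\eta$, the ratio $\varphi_{\mu+\eta}/\varphi_\mu$ is a quotient of two polynomials in the variables $q^{(\alpha_i,\mu)}$,
both with constant term $1$. Clear the denominator and take the coefficient of $q^{(\beta,\mu)}$.
Since $(\alpha_i,\rho)>0$ and $(\beta,\rho)$ is minimal, only the constant terms of the two polynomials contribute. This gives
\begin{equation}\label{eq:low}
q^{(\beta,\eta)}\,b_{\eta,\beta}=a_{\eta,\beta}\qquad\text{for all }\eta\in X .
\end{equation}
Combining \eqref{eq:low}, taken at $\eta+\beta$, with \eqref{eq:shear},
\[
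a_{\eta+\beta,\beta}=q^{(\beta,\eta+\beta)+|\eta|^2/2-|\eta+\beta|^2/2}\,a_{\eta,\beta}=q^{|\beta|^2/2}\,a_{\eta,\beta}.
\]
The set of $\eta$ with $a_{\eta,\beta}\ne0$ is thus finite, nonempty and stable under translation by $\beta$. Hence $\beta=0$.

We have shown that $0\in B$ and that every other $\beta'\in B$ satisfies $(\beta',\rho)>0$.
Therefore the limits exist, $s_\eta=a_{\eta,0}$, and not all of these vanish.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comm}]
Attach to $M$ the Laurent polynomial $s(M)=\sum_\eta s_\eta e^\eta$. For two matrices $M,M'$ in the algebra,
\[
(MM')_{\mu,\mu+\eta}=\sum_{\zeta}M_{\mu,\mu+\zeta}\,M'_{\mu+\zeta,\mu+\eta},
\]
where $\zeta$ runs over a fixed finite set. Taking $\mu=N\rho$ and $N\to\infty$ gives $s(MM')=s(M)s(M')$.
So $s(MM'-M'M)=0$, and Lemma~\ref{lem:symbol} applies.
\end{proof}

\subsection{Two formulas of Cherednik}
Let $k$ be a positive integer. Denote by $P_k^\lambda$ and $\langle\,\cdot\,\rangle_k$ the polynomials and the functional obtained when $\Delta$ is
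replaced with
\[
\Delta_k=\prod_{\alpha\in R}\frac{(e^\alpha;q_\alpha)_\infty}{(q_\alpha^ke^\alpha;q_\alpha)_\infty}.
\]
These are the Macdonald polynomials with $t_\alpha=q_\alpha^k$. We need two results about them.
The first is Macdonald's norm formula, proved in \cite{Ch95}:
\[
\langle P_k^\lambda\,\overline{P_k^\mu}\rangle_k=\delta_{\lambda\mu}\frac{n_k(\lambda+k\rho)}{n_k(k\rho)},
\qquad
n_k(\xi)=\prod_{\alpha>0}
\frac{(q^{(\xi,\alpha)};q_\alpha)_\infty\,(q_\alpha q^{(\xi,\alpha)};q_\alpha)_\infty}
{(q_\alpha^kq^{(\xi,\alpha)};q_\alpha)_\infty\,(q_\alpha^{1-k}q^{(\xi,\alpha)};q_\alpha)_\infty}.
\]
The second is the difference Macdonald--Mehta identity \cite{Ch97}. With $\gamma=\sum_{\eta\in X}q^{|\eta|^2/2}e^\eta$,
and with $e^\eta(q^\xi)=q^{(\eta,\xi)}$, it reads
\[
\langle P_k^\lambda P_k^\mu\,\gamma\rangle_k=
q^{|\lambda|^2/2+|\mu|^2/2+k(\lambda+\mu,\rho)}\,P_k^\lambda(q^{\mu+k\rho})\,P_k^\mu(q^{k\rho})\,\langle\gamma\rangle_k .
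\]

The following limits are known (see \cite{CF}); we recall their derivation.
\begin{lem}\label{lem:limit}
One has $\langle\gamma\rangle>0$, and
\[
\langle P^\lambda\overline{P^\mu}\rangle=\delta_{\lambda\mu}\,\varphi_\lambda,
\qquad
\langle P^\lambda\overline{P^\mu}\gamma\rangle=q^{|\lambda-\mu|^2/2}\,\langle\gamma\rangle .
\]
\end{lem}
\begin{proof}
On the compact torus, $\Delta$ is nonnegative and vanishes only on a null set, and $\gamma$ is positive by Poisson summation.
This gives the first claim. As $k\to\infty$, $\Delta_k\to\Delta$ uniformly, so $P_k^\lambda\to P^\lambda$ coefficientwise.

In $n_k(\lambda+k\rho)$ every factor tends to $1$, except for the last factor of the denominator when $\alpha=\alpha_i$ is simple.
That factor equals $(q^{d_i(\lambda_i+1)};q^{d_i})_\infty$. This gives the norm.

The exponents $\eta$ occurring in $P_k^\lambda$ satisfy $(\lambda+\eta,\rho)\ge0$, with equality only for $\eta=-\lambda^*$. Hence
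$q^{k(\lambda,\rho)}P_k^\lambda(q^{\mu+k\rho})\to q^{-(\lambda^*,\mu)}$, and
$\langle P^\lambda P^\mu\gamma\rangle=q^{|\lambda-\mu^*|^2/2}\langle\gamma\rangle$. It remains to use $\overline{P^\mu}=P^{\mu^*}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:C}]
Computing $\langle P^\lambda P^\nu\overline{P^\kappa}\rangle$ in two ways gives
\begin{equation}\label{eq:adj}
c^{\lambda,\nu}_\kappa\,\varphi_\kappa=c^{\lambda^*,\kappa}_\nu\,\varphi_\nu .
\end{equation}
If this is nonzero, then $\kappa\le\lambda+\nu$ and $\nu\le\lambda^*+\kappa$ in the dominance order.
So $-\lambda^*\le\kappa-\nu\le\lambda$, and $C^\lambda$ is a band matrix. Next, computing
$\langle P^\lambda P^\mu\overline{P^\kappa}\gamma\rangle/\langle\gamma\rangle$ in two ways gives
\[
\sum_\nu c^{\lambda,\mu}_\nu\,q^{|\nu-\kappa|^2/2}=\sum_\nu q^{|\mu-\nu|^2/2}\,c^{\lambda^*,\kappa}_\nu .
\]
Divide by $\varphi_\kappa$ and apply \eqref{eq:adj} on the right. The result is $(C^\lambda G)_{\mu\kappa}=(GC^\lambda)_{\mu\kappa}$.
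\end{proof}

\section{Counting homomorphisms}\label{sec:count}
Throughout this section $q=1/p$, and dimensions are taken over $\FF_p$.

\subsection{Tops and socles}
We record the top and the socle of a module $F$ as dominant weights:
\[
\tp F=\sum_i\frac{\dim\Hom(F,\sS_i)}{d_i}\,\omega_i,
\qquad
\soc F=\sum_i\frac{\dim\Hom(\sS_i,F)}{d_i}\,\omega_i .
\]

\begin{lem}\label{lem:surj}
Let $\kappa\in X_+$. Both $\Hom(\sP_\kappa,F)$ and $\Hom(F,\sI_\kappa)$ have $q^{-(\kappa,\dv F)}$ elements.
The proportion of surjective maps in the first space is $\varphi_\kappa/\varphi_{\kappa-\tp F}$, and the proportion of injective maps in the second is
$\varphi_\kappa/\varphi_{\kappa-\soc F}$.
\end{lem}
\begin{proof}
The functor $\Hom(\sP_\kappa,-)$ is exact, and on $\sS_i$ it has dimension $d_i\kappa_i=(\kappa,\alpha_i)$. This gives the cardinality.
A map $\sP_\kappa\to F$ is surjective if and only if its composite with the projection of $F$ onto its top is.
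For a uniformly random map, this composite is uniformly random as well, since $\sP_\kappa$ is projective.
If $\tp F=\sum_i\tau_i\omega_i$, it amounts to one $\tau_i\times\kappa_i$ matrix over $\FF_{p^{d_i}}$ for each $i$.
Such a matrix has rank $\tau_i$ with probability $\prod_{j=\kappa_i-\tau_i+1}^{\kappa_i}(1-q^{d_ij})$ if $\tau_i\le\kappa_i$, and never otherwise.
The statements about $\sI_\kappa$ are dual.
\end{proof}

Apart from finite-dimensionality, the proof of Proposition~\ref{prop:H} uses one property of $\Pi$.
It is Crawley-Boevey's formula \cite[Lemma~1]{CB}: for any two modules,
\begin{equation}\label{eq:CB}
\dim\Ext^1(F,F')=\dim\Hom(F,F')+\dim\Hom(F',F)-(\dv F,\dv F').
\end{equation}
Every term is unchanged by extension of scalars. So the formula holds over finite fields, and it descends from $\tilde\Pi$ to $\Pi$
when $R$ is not simply laced.

Fix $\lambda\in X_+$. To a submodule $U\subseteq\sP_\lambda$ we attach three weights:
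\[
\eta_U=\lambda-\dv(\sP_\lambda/U),\qquad \sigma_U=\soc(\sP_\lambda/U),\qquad \tau_U=\tp U .
\]
\begin{lem}\label{lem:topsoc}
For every submodule $U\subseteq\sP_\lambda$, one has $\tau_U=\sigma_U+\eta_U$.
\end{lem}
\begin{proof}
Let $F=\sP_\lambda/U$. From the exact sequence
\[
0\to\Hom(F,\sS_i)\to\Hom(\sP_\lambda,\sS_i)\to\Hom(U,\sS_i)\to\Ext^1(F,\sS_i)\to0
\]
and from \eqref{eq:CB}, we get $\dim\Hom(U,\sS_i)=(\lambda,\alpha_i)+\dim\Hom(\sS_i,F)-(\dv F,\alpha_i)$.
In other words $(\tau_U,\alpha_i)=(\sigma_U+\eta_U,\alpha_i)$ for all $i$.
\end{proof}

\subsection{The double count}
\begin{proof}[Proof of Proposition~\ref{prop:H}]
A map $f:\sP_\lambda\to\sI_\mu$ with kernel $U$ is the same thing as an injective map $\sP_\lambda/U\to\sI_\mu$.
It has $\dv\im f=\lambda+\mu-\nu$ exactly when $\nu=\mu+\eta_U$. By Lemma~\ref{lem:surj} the number of such maps is
$q^{-(\mu,\lambda-\eta_U)}\varphi_\mu/\varphi_{\mu-\sigma_U}$. Since
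\[
\tfrac12\big(|\lambda+\mu|^2-|\mu+\eta|^2\big)-(\mu,\lambda-\eta)=\tfrac12\big(|\lambda|^2-|\eta|^2\big),
\]
we find
\begin{equation}\label{eq:H}
H^\lambda_{\mu\nu}=\sum_{U:\ \eta_U=\nu-\mu}q^{(|\lambda|^2-|\eta_U|^2)/2}\,\frac{\varphi_\mu}{\varphi_{\mu-\sigma_U}} .
\end{equation}
There are finitely many submodules $U$, so $H^\lambda$ is a band matrix.

Let $K=q^{|\lambda|^2/2+|\mu-\kappa|^2/2}/\varphi_\kappa$. From \eqref{eq:H} and Lemma~\ref{lem:topsoc},
\begin{align}\label{eq:HG}
(H^\lambda G)_{\mu\kappa}&=K\sum_U q^{(\eta_U,\mu-\kappa)}\,\frac{\varphi_\mu}{\varphi_{\mu-\sigma_U}},
\\\label{eq:GH}
(GH^\lambda)_{\mu\kappa}&=K\sum_U q^{(\eta_U,\mu-\kappa)}\,\frac{\varphi_\kappa}{\varphi_{\kappa-\tau_U}}.
\end{align}
A priori the first sum is restricted to those $U$ for which $\mu+\eta_U$ is dominant, and the second to those for which $\kappa-\eta_U$ is.
Both restrictions can be dropped. A nonzero term of \eqref{eq:HG} has $\mu-\sigma_U\in X_+$, and then
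$\mu+\eta_U=(\mu-\sigma_U)+\tau_U$ is dominant. A nonzero term of \eqref{eq:GH} has $\kappa-\tau_U\in X_+$, and then
$\kappa-\eta_U=(\kappa-\tau_U)+\sigma_U$ is dominant.

To compare the two sums, count the pairs of maps
\[
\sP_\kappa\xrightarrow{\ g\ }\sP_\lambda\xrightarrow{\ f\ }\sI_\mu,\qquad f\circ g=0 .
\]
For a given $U$, the number of pairs with $\im g\subseteq U\subseteq\ker f$ is, by Lemma~\ref{lem:surj},
\[
q^{-(\kappa,\dv U)-(\mu,\dv(\sP_\lambda/U))}=K'\,q^{(\eta_U,\mu-\kappa)},
\qquad
K'=q^{-(\kappa,\dv\sP_\lambda-\lambda)-(\mu,\lambda)}.
\]
Among these pairs, the proportion with $\ker f=U$ is $\varphi_\mu/\varphi_{\mu-\sigma_U}$, and the proportion with $\im g=U$ is
$\varphi_\kappa/\varphi_{\kappa-\tau_U}$. Sorting the pairs by $\ker f$ thus gives $K'$ times the sum in \eqref{eq:HG}.
Sorting them by $\im g$ gives $K'$ times the sum in \eqref{eq:GH}. The two sums are therefore equal.
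\end{proof}
This completes the proof of Theorem~\ref{thm:main}.

\subsection{Nonvanishing}
\begin{proof}[Proof of Theorem~\ref{thm:support}]
We must show that if $c^{\lambda,\mu}_\nu$ is not the zero polynomial, then $c^{\lambda,\mu}_\nu(0)\ne0$.
In this case $v=\lambda+\mu-\nu=\sum_iv_i\alpha_i$ has nonnegative integer coefficients. Work in characteristic $2$, say.
Let $\Lambda_v$ be the variety of $\Pi$-module structures on a graded vector space of dimension $v$, and $GL_v=\prod_iGL_{v_i}$.

Choose an orientation of the Dynkin diagram. The space of representations of this quiver of dimension $v$ has finitely many $GL_v$-orbits,
and $\Lambda_v$ is the union of their conormal bundles \cite[\S14]{Lus91}.
Every irreducible component of $\Lambda_v$ therefore has the dimension of that space, which is $\dim GL_v-|v|^2/2$.
The conditions $\lambda-\tp F\in X_+$ and $\mu-\soc F\in X_+$ define an open subset $\Lambda^\circ\subseteq\Lambda_v$.

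A map with image isomorphic to $F$ is a surjection onto $F$ followed by an injection, and this factorization is unique up to $\Aut F$.
So Theorem~\ref{thm:main} and Lemma~\ref{lem:surj} give
\[
c^{\lambda,\mu}_\nu(1/p)=\frac{p^{|v|^2/2}}{\#GL_v(\FF_p)}\sum_{F\in\Lambda^\circ(\FF_p)}
\frac{\varphi_\lambda\,\varphi_\mu}{\varphi_{\lambda-\tp F}\,\varphi_{\mu-\soc F}} .
\]
The left-hand side is nonzero for some $p=2^m$, so $\Lambda^\circ$ is nonempty.
Now let $m\to\infty$ through values for which all components of $\Lambda^\circ$ are defined over $\FF_{2^m}$.
The summands tend to $1$ uniformly. By the Lang--Weil estimate, the right-hand side tends to the number of components of $\Lambda^\circ$,
which is positive.
\end{proof}

\section{Negative structure constants}\label{sec:neg}
\subsection{A line with three points removed}\label{sec:D4}
We first prove \eqref{eq:D4}. Let $R=D_4$. We use right modules, compose paths from left to right, and denote by $e_i$ the trivial path at $i$, so that
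$\sP_{\omega_0}=e_0\Pi$. For $j=1,2,3$ let $x_j$ be the path $0\to j\to0$. The relations of $\Pi$ say that the paths $j\to0\to j$ vanish and that
$x_1+x_2+x_3=0$. In particular $x_j^2=0$, and $x_1x_2+x_2x_1=x_3^2=0$.

Let $V$ be a plane spanned by three vectors $x_1,x_2,x_3$ with sum zero, and let $E=\FF_p\oplus V\oplus\bigwedge^2V$ be its exterior algebra.
The relations show that $e_0\Pi e_0$ is a quotient of $E$, and that $e_0\Pi e_j$ is a quotient of $E/Ex_j\cong Ex_j$.
Conversely, place $E$ at vertex $0$ and $Ex_j$ at vertex $j$. Let $0\to j$ act as right multiplication by $x_j$, and $j\to0$ as the inclusion.
This is a $\Pi$-module generated by $1\in E$, so it is $\sP_{\omega_0}$.

Its socle is the line $\bigwedge^2V$ at vertex $0$, so it embeds in $\sI_{\omega_0}$. The latter is dual to $\Pi e_0$, and reversal of paths shows
that $\Pi e_0$ and $e_0\Pi$ have the same dimension. Hence $\sI_{\omega_0}\cong\sP_{\omega_0}$, and the maps to be counted are the left multiplications by elements
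$y=y_0+y_1+y_2$ of $E$, where $y_d$ has degree $d$. The image of $y$ is $yE$ at vertex $0$ and $yEx_j$ at vertex $j$.
Recall that $\omega_0=2\alpha_0+\alpha_1+\alpha_2+\alpha_3$. We obtain the following table.
\[
\renewcommand\arraystretch{1.3}
\begin{array}{l|c|c|c|c}
y&\dv\im y&\nu&\text{number of }y&\frac12(|2\omega_0|^2-|\nu|^2)\\\hline
y=0&0&2\omega_0&1&0\\
y_0=y_1=0,\ y_2\ne0&\alpha_0&\omega_1+\omega_2+\omega_3&p-1&1\\
y_0=0,\ y_1\in\FF_p^\times x_j&\omega_0-\alpha_j&2\omega_j&p(p-1)&2\\
y_0=0,\ y_1\notin\bigcup_j\FF_px_j&\omega_0&\omega_0&p(p-1)(p-2)&3\\
y_0\ne0&2\omega_0&0&p^3(p-1)&4
\end{array}
\]
By Theorem~\ref{thm:main}, \eqref{eq:D4} holds for $q=1/p$. Both sides are polynomial in $q$, so it holds identically.

Any diagram of type $D$ or $E$ contains a subdiagram $Y$ of type $D_4$, centred at its trivalent vertex $0$.
Take $\lambda=\mu=\omega_0$ and $\nu=\lambda+\mu-v$, where $v$ is the highest root of $Y$.
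A map whose image is supported on $Y$ goes from the largest quotient of $\sP_\lambda$ supported on $Y$ to the largest submodule of $\sI_\mu$ supported on $Y$.
These are the corresponding projective and injective modules over the preprojective algebra of $Y$.
The exponent $\frac12(|\lambda+\mu|^2-|\nu|^2)=(\lambda+\mu,v)-\frac12|v|^2$ is also the same as for $Y$.
Hence $c^{\lambda,\mu}_\nu=(1-q)(1-2q)$, which is the first assertion of Theorem~\ref{thm:neg}(a).

\subsection{Heckman--Opdam polynomials}\label{sec:HO}
The example suggests examining the same coefficient as $q\to1$. Here a direct computation is possible.
For $k\ge0$, define an operator on $W$-invariant Laurent polynomials by
\[
L\,e^\eta=\Big(|\eta|^2+k\sum_{\alpha>0}(\eta,\alpha)\frac{1+e^{-\alpha}}{1-e^{-\alpha}}\Big)e^\eta .
\]
Let $m_\lambda$ be the orbit sum of $e^\lambda$. Expanding the fractions in powers of $e^{-\alpha}$ gives
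\begin{equation}\label{eq:L}
L\,m_\lambda=E_\lambda m_\lambda+2k\sum_{\substack{\mu\in X_+\\\mu<\lambda}}
\Bigg(\sum_{\substack{\alpha>0,\ j\ge1\\\mu+j\alpha\in W\lambda}}(\mu+j\alpha,\alpha)\Bigg)m_\mu,
\qquad E_\lambda=|\lambda|^2+2k(\lambda,\rho).
\end{equation}
One has $E_\mu<E_\lambda$ for dominant $\mu<\lambda$, and $J^\lambda$ is the unique eigenfunction of $L$ of the form
$m_\lambda+\text{lower terms}$ \cite{HO}.

\begin{lem}\label{lem:levi}
Let $Y$ be a connected subdiagram, and suppose that $\lambda+\mu-\nu$ is a sum of simple roots of $Y$.
Then the coefficient of $J^\nu$ in $J^\lambda J^\mu$ is equal to the corresponding coefficient for the root system of $Y$ and the restricted weights.
\end{lem}
\begin{proof}
Let $Q_Y^+$ be the set of sums of simple roots of $Y$. Let $\hat J^\lambda$ consist of the terms of $J^\lambda$ with exponents in $\lambda-Q_Y^+$.
It is invariant under the Weyl group of $Y$. Keep only these exponents in the equation $LJ^\lambda=E_\lambda J^\lambda$.
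The positive roots outside the root system of $Y$ then contribute only through the constant terms of their fractions.
Their sum is orthogonal to $Y$, so they contribute a scalar. Hence $\hat J^\lambda$ is the Heckman--Opdam polynomial of $Y$,
multiplied by the exponential of the component of $\lambda$ orthogonal to $Y$.

Now keep only the exponents in $\lambda+\mu-Q_Y^+$ in the expansion of $J^\lambda J^\mu$. The left-hand side becomes $\hat J^\lambda\hat J^\mu$.
On the right, $J^\nu$ becomes $\hat J^\nu$ if $\nu\in\lambda+\mu-Q_Y^+$, and $0$ otherwise.
\end{proof}

A diagram that is not of type $A$ contains $D_4$ if it is simply laced, and contains $B_2$ or is $G_2$ otherwise.
Dominant weights $\lambda,\mu$ of a subdiagram extend by zero to the whole diagram, and the weight $\nu$ then remains dominant.
So it is enough to treat these three root systems. We do $D_4$ here and the other two in Appendix~\ref{app:rank2}.

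Write $u_N$ for the sum of the $e^\eta$ over all $\eta$ in the root lattice with $|\eta|^2=N$. In type $D_4$,
\[
u_2=m_{\omega_0},\qquad u_4=m_{2\omega_1}+m_{2\omega_2}+m_{2\omega_3},\qquad u_6=m_{\omega_1+\omega_2+\omega_3},\qquad u_8=m_{2\omega_0}.
\]
These have $24$, $24$, $96$ and $24$ terms. A given root has scalar product $2,1,0,-1,-2$ with $1,8,6,8,1$ roots respectively, so
\[
u_2^2=u_8+2u_6+6u_4+8u_2+24 .
\]
To apply \eqref{eq:L} we need the scalar products of a dominant weight $\mu$ with the twelve positive roots.
For $\mu=\omega_0$ they are $0$ (three times), $1$ (eight times) and $2$ (once).
For $\mu=2\omega_j$ they are $0$ and $2$ (six times each). For $\mu=\omega_1+\omega_2+\omega_3$ exactly one of them is $0$. Since
$|\mu+j\alpha|^2=|\mu|^2+2j(\mu,\alpha)+2j^2$, we find
\begin{align*}
Lu_2&=(2+10k)\,u_2+48k,\\
Lu_4&=(4+12k)\,u_4+12k\,u_2,\\
Lu_6&=(6+18k)\,u_6+24k\,u_4+48k\,u_2,\\
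Lu_8&=(8+20k)\,u_8+4k\,u_6+8k\,u_2+96k .
\end{align*}
The first line gives $J^{\omega_0}=u_2+24k/(5k+1)$.

Let $\ell(f)$ be the coefficient of $J^{\omega_0}$ in the expansion of $f$. Then $\ell(1)=0$, $\ell(u_2)=1$ and $\ell(Lf)=(2+10k)\,\ell(f)$.
The other three lines yield in turn
\[
\ell(u_4)=\frac{-6k}{k+1},\qquad
\ell(u_6)=\frac{12k(2k-1)}{(k+1)(2k+1)},\qquad
\ell(u_8)=\frac{-4k(14k^2-3k+1)}{(k+1)(2k+1)(5k+3)} .
\]
Therefore
\[
\ell(u_2^2)=\ell(u_8)+2\ell(u_6)+6\ell(u_4)+8=-\frac{24(4k^2+4k-1)}{(2k+1)(5k+3)},
\]
and
\[
\ell\big(J^{\omega_0}J^{\omega_0}\big)=\ell(u_2^2)+\frac{48k}{5k+1}=\frac{24\,(1+7k-2k^2)}{(2k+1)(5k+1)(5k+3)} .
\]
At $k=1$ this equals $1$, the multiplicity of the adjoint representation in its tensor square, as it should.
Together with Lemma~\ref{lem:levi}, this finishes the proof of Theorem~\ref{thm:neg}(a).

\appendix
\section{The root systems \texorpdfstring{$B_2$ and $G_2$}{B2 and G2}}\label{app:rank2}
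We prove Theorem~\ref{thm:neg}(b) by the method of Section~\ref{sec:HO}, with the same notation $u_N$.
Let $\theta_s$ and $\theta_l$ be the dominant short and long roots.

In type $B_2$ we have $u_2^2=u_8+2u_4+4$, and \eqref{eq:L} gives
\begin{gather*}
Lu_2=(2+6k)\,u_2+8k,\qquad Lu_4=(4+8k)\,u_4+4k\,u_2+16k,\\
Lu_8=(8+12k)\,u_8+8k\,u_4+8k\,u_2+16k .
\end{gather*}
So $J^{\theta_s}=u_2+4k/(3k+1)$. If $\ell$ denotes the coefficient of $J^{\theta_s}$, then
\[
\ell(u_4)=\frac{-2k}{k+1},\qquad \ell(u_8)=\frac{-4k(1-k)}{3(k+1)^2},
\]
and
\[
\ell\big(J^{\theta_s}J^{\theta_s}\big)=\ell(u_8)+2\ell(u_4)+\frac{8k}{3k+1}=\frac{8k(1-k)}{3(k+1)^2(3k+1)} .
\]

In type $G_2$ we have $u_2^2=u_8+2u_6+2u_2+6$ and $u_2u_6=u_{14}+2u_8+2u_2$. Also $Lu_2=(2+10k)\,u_2+12k$, and
\begin{align*}
Lu_6&=(6+18k)\,u_6+12k\,u_2+\text{constant},\\
Lu_8&=(8+20k)\,u_8+4k\,u_6+\cdots,\\
Lu_{14}&=(14+28k)\,u_{14}+28k\,u_8+28k\,u_6+\cdots,
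\end{align*}
where the dots stand for combinations of $u_2$ and $1$. So $J^{\theta_s}=u_2+6k/(5k+1)$ and $J^{\theta_l}=u_6+a\,u_2+\text{constant}$,
with $a=3k/(2k+1)$. If $\ell$ now denotes the coefficient of $J^{\theta_l}$, then $\ell(1)=\ell(u_2)=0$, $\ell(u_6)=1$,
\[
\ell(u_8)=\frac{-2k}{k+1},\qquad \ell(u_{14})=\frac{-14k(1-k)}{(k+1)(5k+4)},
\]
and
\[
\ell\big(J^{\theta_s}J^{\theta_l}\big)=\ell(u_{14})+(2+a)\,\ell(u_8)+2a+\frac{6k}{5k+1}
=\frac{18k(1-k)(3k+1)}{(k+1)(2k+1)(5k+1)(5k+4)} .
\]
Both coefficients are negative for $k>1$.

\section{A Hall polynomial at negative parameter}\label{app:negt}
In this appendix $P_\lambda$ is the Hall--Littlewood function with parameter $t$, that is, the Macdonald function of type $A$ at $q=0$,
and $e_r$ is the elementary symmetric function. The Pieri rule for $e_r$ \cite[III (3.2)]{Mac95} gives
\[
P_{(2,2)}=e_2^2-(1+t)\,e_1e_3+(t+t^3)\,e_4 .
\]
By the same rule, the coefficient of $P_{(4,3,2,1)}$ in $e_re_{4-r}P_{(3,2,1)}$ is a sum over the $r$-element subsets $I\subseteq\{1,2,3,4\}$,
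namely the rows lengthened by $e_r$. The subset $I$ contributes one factor $1+t$ for each $i\in I$ with $i\ge2$ and $i-1\notin I$.
For $r=2,1,0$ the sum is $1+4(1+t)+(1+t)^2$, $1+3(1+t)$ and $1$ respectively. The coefficient of $P_{(4,3,2,1)}$ in $P_{(2,2)}P_{(3,2,1)}$ is therefore
\[
2-2t^2+t^3 .
\]
This is negative for $-1\le t\le-0.84$. So even in type $A$, positivity does not extend to the square $-1<q,t\le0$ considered in
\cite[Sect.~1.2]{Matveev}.

\end{document}
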